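# Soliton resolution for the good Boussinesq equation in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $H^1\times L^2$ solution of the good Boussinesq equation either blows up in finite time, or stays bounded and decomposes into separating solitons plus radiation. The radiation tends to zero in the energy norm on unit intervals, uniformly on the line, and leaves the interior of the light cone. We assume no smallness, symmetry, spatial decay, spectral condition or a priori bound.

## 1. Introduction

We study $u_{tt}-u_{xx}+u_{xxxx}+(u^2)_{xx}=0$ in the form
$$u_t=v_x,\qquad v_t=(-u_{xx}+u-u^2)_x,\qquad \mathbf u=(u,v)\in X=H^1(\mathbb R)\times L^2(\mathbb R).\tag{1.1}$$
The energy $E=\frac12\|\mathbf u\|_X^2-\frac13\int u^3$ is conserved. The solitons are $\mathbf Q_c(x-ct)$, where
$$\mathbf Q_c=(Q_c,-cQ_c),\qquad Q_c(x)=\tfrac32(1-c^2)\operatorname{sech}^2\big(\tfrac12\sqrt{1-c^2}\,x\big),\qquad |c|<1.$$
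They are orbitally stable exactly when $|c|>\frac12$ (see [2]), and some solutions blow up.

### Previous results

The energy-space results concern small data, or the dynamics near or below one soliton.

* Muñoz, Poblete and Pozo [15] proved decay of small solutions in growing regions.
* Maulén [13] treated the nonlinearity $|u|^{p-1}u$, $p\ge2$. For even–odd solutions that stay near the standing wave, he proved local convergence of $u$. He asked about data without parity and about the convergence of $u_x$ and $v$.
* Maulén and Muñoz [14] proved asymptotic stability for a range of stable speeds. Bae, Cuccagna, Del Santo and Maeda [2] covered all stable speeds for $1<p<5$, including (1.1) with $|c|>\frac12$.
* For high powers, Li, Wang and Zhang [12] classified even–odd solutions with energy at most slightly above that of the ground state.

Inverse scattering gives finer asymptotics, for Schwartz data under spectral hypotheses. Charlier, Lenells and Wang [4] treat generic solitonless data for the equation without the term $u_{xx}$; see also [18]. Charlier and Lenells [3] prove soliton resolution for the "bad" Boussinesq equation. To my knowledge, no resolution theorem was known for general solutions of (1.1), even for Schwartz data.

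### New results

**Theorem 1.** *Let $\mathbf u\in C([0,\infty);X)$ solve (1.1). Then $\limsup_{t\to\infty}\|\mathbf u(t)\|_X^2\le 6E$. Moreover, there are*

* *a number $N\in\{0,1,\dots,\infty\}$ and $N$ speeds $c_j\in(-1,1)$ with $\sum_j(1-c_j^2)^{3/2}\le E$,*
* *$C^1$ functions $x_j$ with $x_j'(t)\to c_j$ and $|x_i(t)-x_j(t)|\to\infty$ for $i\ne j$,*
* *a nondecreasing integer-valued function $J(t)\to N$,*

*such that $\mathbf e(t)=\mathbf u(t)-\sum_{j\le J(t)}\mathbf Q_{c_j}(\cdot-x_j(t))$ satisfies, as $t\to\infty$,*
$$\sup_{y\in\mathbb R}\|\mathbf e(t)\|_{H^1\times L^2(y,y+1)}\to0,\tag{1.2}$$
$$\|\mathbf e(t)\|_{H^1\times L^2(|x|<\gamma t)}\to0\quad\text{for every }\gamma<1.\tag{1.3}$$

In Section 3 we attach to each datum in $X$ a holomorphic function $a(k)$ on $\{3(\operatorname{Re}k)^2-(\operatorname{Im}k)^2>3\}$.

**Theorem 2.** *In Theorem 1, the zeros of $a$ are exactly the numbers $-c_j\pm\sqrt{3(1-c_j^2)}$ that lie outside $[-1,1]$. In particular, a global solution is pure radiation if and only if $a$ has no zeros. If $a$ has a zero outside $[-2,2]$, the solution blows up in finite time.*

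**Corollary 3.** *Let $|c|<1$ and let $\delta>0$ be small. Suppose $\inf_y\|\mathbf u(t)-\mathbf Q_c(\cdot-y)\|_X\le\delta$ for all $t\ge0$. Then there are $c_+=c+O(\delta)$ and $x(t)$, with $x'(t)\to c_+$, such that $\mathbf u(x(t)+\cdot,t)\to\mathbf Q_{c_+}$ in $H^1\times L^2$ on compact sets.*

For the quadratic nonlinearity, the corollary answers the questions from [13] mentioned above, at every speed.

The speeds in Theorem 1 need not be distinct. The solution $u=6\partial_x^2\log(\cosh x+\sqrt3\,t)$ resolves into two standing waves at $\pm\log t+O(1)$.

The proof uses the Lax pair, so it does not cover other powers. We do not claim that the radiation is asymptotic to a linear wave.

### Method

We show that every weak limit of translates of the solution, as $t\to\infty$, is zero or one soliton. The Lax operator is not self-adjoint, but its eigenfunctions evolve by a heat equation. Sturm's theorem on zeros then forces the Weyl functions of each limit to map the upper half-plane into itself (Section 4). Next we show that the limits are reflectionless (Section 5), and Liouville's theorem identifies them (Section 6).

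The idea that limit points should be reflectionless comes from Remling's theorem for shifts of Jacobi matrices [16]. Kotani [11] proved a KdV version for special data; see also [17].

## 2. Preliminaries

The linear flow of (1.1) is unitary on $X$, and $\mathbf u\mapsto(0,-(u^2)_x)$ is locally Lipschitz on $X$. So the local existence time depends only on the norm, solutions are unique in $L^\infty_tX$ and depend continuously on the data, and higher regularity persists.

By Arzelà–Ascoli and uniqueness, the flow is also weakly continuous. If data converge weakly, the solutions converge weakly at each time of a fixed interval around $0$, and their first components converge locally uniformly.

From now on $\mathbf u$ is a solution on $[0,\infty)$, not assumed bounded. The next lemma is Levine's concavity argument with a regularized antiderivative (compare [12]).

**Lemma 2.1.** $\int_0^T\|\mathbf u\|_X^2\,dt\le C(1+T)$.

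*Proof.* Write $u(0)=u_\flat+\partial_xW_0$, where $W_0\in H^2$ and $u_\flat$ is a low-frequency part with small $H^1$ norm. Put $W=W_0+\int_0^tv$, so that $W_x=u-u_\flat$. Then $I=\|W\|_2^2$ satisfies
$$I''=5\|v\|_2^2+\|u\|_{H^1}^2-6E+2\langle u_\flat,u\rangle_{H^1}-2\int u_\flat u^2\ \ge\ 5\|v\|_2^2+\tfrac12\|u\|_{H^1}^2-C_0.$$
Where $s=\sqrt I$ is positive, this gives $2ss''\ge3s'^2-C_0$. If $s'>\sqrt{2C_0}$ at some time, then $ss''\ge\frac54s'^2$ from then on. So $s^{-1/4}$ would be positive, concave and strictly decreasing on a half-line, which is impossible. Hence $I'\le C(1+t)$, and we integrate the displayed inequality. ∎

Set $U=(q,r)(x,t)=(2u,4v)(2\sqrt3\,x,4\sqrt3\,t)$. Then
$$q_t=r_x,\qquad r_t=(4q-\tfrac13q_{xx}-2q^2)_x.\tag{2.1}$$
The solitons become $S_\sigma=(q_\sigma,-\sigma q_\sigma)$, with speed $\sigma=2c\in(-2,2)$.

Put $P=3q-3$ and $R=\frac32(q_x+r)$. A direct computation shows that (2.1) is the compatibility condition of the classical Lax pair (see [8])
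$$\psi'''+P\psi'+R\psi=\lambda\psi,\qquad \psi_t=\psi_{xx}+2q\psi.\tag{2.2}$$
The adjoint system is
$$\chi'''+P\chi'+\tfrac32(q_x-r)\chi=-\lambda\chi,\qquad \chi_t=-\chi_{xx}-2q\chi.\tag{2.3}$$
We call $\Psi=(\psi,\psi',\psi'')^T$ a *column solution* and $\eta=(\chi''+P\chi,-\chi',\chi)$ a *row solution*.

**Lemma 2.2.** *There is a continuous matrix $\mathcal F(x,t;\lambda)$, entire in $\lambda$ and real for real $\lambda$, with $\mathcal F(0,0)=\mathrm{Id}$ and $\det\mathcal F=e^{6t}$. Its columns are column solutions, and the rows of $\mathcal F^{-1}$ are row solutions. If uniformly bounded solutions converge weakly on a compact time interval, their matrices converge locally uniformly. At times when $\|U(t)\|_X\le M$,*
$$|\mathcal F(x,t;\lambda)^{\pm1}|\le C_Me^{C(|x|+t)},\quad\text{locally uniformly in }\lambda.\tag{2.4}$$

*Proof.* For smooth solutions, (2.2) is a compatible system $\Psi_x=A\Psi$, $\Psi_t=B\Psi$, with $\operatorname{tr}A=0$ and $\operatorname{tr}B=6$. Its dual system is (2.3).

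In general, define $\psi$ by solving the ODE at the initial time and then solving the heat equation. Under bounded weak convergence of $U$, these functions converge locally uniformly, with a common bound $Ce^{C|x|}$. If they solve the ODE at each time, they are bounded in $H^3_{\rm loc}$. So they converge in $C^2_{\rm loc}$, and the limit solves the ODE. Applied to smooth approximations, this constructs $\mathcal F$. Applied again, it gives the continuity statement.

The maximum principle gives $|\psi(x,t)|\le C\cosh(Kx)\exp(K^2t+2\int_0^t\|q\|_\infty)$. Lemma 2.1, the ODE at time $t$ and the determinant formula now give (2.4). ∎

**Sturm's theorem** (Angenent [1]). *Let $h$ be a real solution of $h_t=h_{xx}+V h$, with $V$ bounded, $|h|\le Ce^{C|x|}$ and $h(\cdot,t)\not\equiv0$. After the initial time, the zeros of $h(\cdot,t)$ are isolated. If $h\neq0$ on the vertical sides of a rectangle, the number of zeros on horizontal sections is finite and nonincreasing. It drops strictly across each time at which there is a multiple zero.*

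**Lemma 2.3.** *Let $F_n$ be holomorphic on a disc or an upper half-disc, and let $T_n\to\infty$. Suppose $|F_n|\le e^{CT_n}$, and $\limsup T_n^{-1}\log|F_n|<0$ almost everywhere. For a half-disc, suppose also that $|F_n|\le1$ a.e. on the diameter. Then, on the concentric disc or half-disc of half the radius, $|F_n|\le1$ for large $n$ and $F_n\to0$ locally uniformly.*

*Proof.* Put $h_n=T_n^{-1}\log|F_n|$. Choose a concentric circle or semicircle of nearly full radius on which $\limsup h_n<0$ a.e., and parametrize it by the angle $\vartheta$. Dominated convergence gives $\int h_n^+d\vartheta\to0$. Fatou's lemma gives $\liminf\int h_n^-|\sin\vartheta|\,d\vartheta>0$.

Seen from a point $z$ of the smaller domain, harmonic measure on this curve has density comparable to $1$ for a disc, and to $\operatorname{Im}z\,\sin\vartheta$ for a half-disc. By subharmonicity, $h_n(z)\le-c$ or $h_n(z)\le-c\operatorname{Im}z$, respectively, for large $n$. ∎

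## 3. Jost solutions and limit profiles

Write $\lambda=\lambda(k)=k^3-3k$. The hyperbola $\Sigma=\{3(\operatorname{Re}k)^2-(\operatorname{Im}k)^2=3\}$ divides $\mathbb C$ into domains $D_-,D_0,D_+$, from left to right.

For $\lambda\notin(-\infty,-2]\cup[2,\infty)$, the three roots are $k_1\in D_-$, $k_2\in D_0$ and $k_3\in D_+$. Their real parts are strictly increasing. If $\operatorname{Im}\lambda>0$, then $\operatorname{Im}k_1,\operatorname{Im}k_3>0>\operatorname{Im}k_2$. The reflection $(q,r)(x,t)\mapsto(q,-r)(-x,t)$ exchanges $k$ and $-k$.

Since $L^2$ potentials are long range, we correct the free phase. Define
$$\Phi_1=\int_0^xq(\cdot,0)+\int_0^tr,\qquad 2\Phi_2=q+\int_0^xr(\cdot,0)+\int_0^t(4q-\tfrac13q_{xx}-2q^2),$$
$$\Theta(k;x,t)=kx+k^2t-\frac{k\Phi_1+\Phi_2}{k^2-1}.$$
Then $\Theta_x=k-(3kq+R)/\lambda'(k)$ and $\sum_j\Theta(k_j)=6t$.

The two time integrals have $H^{-1}$ norm $O(1+t)$, by Lemma 2.1. Their $x$-derivatives are $q(t)-q(0)$ and $r(t)-r(0)$. So they vanish at $x=\pm\infty$, and interpolation gives
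$$|\Phi_1|+|\Phi_2|\le C_M(1+|x|+t)^{1/2}\quad\text{when }\|U(t)\|_X\le M.\tag{3.1}$$

Let $e=(1,k,k^2)^T$ and $\tilde e=(k^2-3,k,1)$, so that $\tilde ee=\lambda'(k)$. The following is a Hartman–Wintner type asymptotic integration.

**Lemma 3.1.** *For $k\in D_+$ there are a column solution $\Psi(k)$ and a row solution $\eta(k)$, holomorphic in $k$, such that for all $t$*
$$m:=\exp(-\Theta)\Psi\to e\ \ (x\to-\infty),\qquad \tilde m:=\exp(\Theta)\eta\to\tilde e\ \ (x\to+\infty).$$
*The product $a(k)=\eta(k)\Psi(k)$ is independent of $(x,t)$, and the following hold.*

1. *We have $m=ye+z$ with $\|y\|_\infty+\|y'\|_{L^1\cap L^2}+\|z\|_{H^1}\le C$, and likewise for $\tilde m$. The constant depends only on $\|U(t)\|_X$, locally uniformly in $k$. At the opposite ends, $m\to ae/\lambda'$ and $\tilde m\to a\tilde e/\lambda'$. All limits are locally uniform in $k$ and $t$.*
2. *For some $\delta=\delta(k)>0$, columns annihilated by $\eta(k)$ are $O(e^{(\operatorname{Re}k-2\delta)x})$ at $+\infty$. Rows annihilating $\Psi(k)$ are $O(e^{-(\operatorname{Re}k-2\delta)x})$ at $-\infty$.*
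3. *A column that is $O(e^{(\operatorname{Re}k-\delta)x})$ at $-\infty$ is a multiple of $\Psi(k)$. A row that is $O(e^{-(\operatorname{Re}k-\delta)x})$ at $+\infty$ is a multiple of $\eta(k)$.*

*The reflected statements hold for $k\in D_-$.*

*Proof.* Fix $t$ and write $A=A_0+V$, with $A_0$ the free matrix and $V\in L^2$. Let $\pi=\mathrm{Id}-e\tilde e/\lambda'$, and write $m=ye+z$ with $z=\pi m$. The ODE becomes
$$y'=\tilde eVz/\lambda',\qquad z'=(A_0-k+\pi V-\tilde eVe/\lambda')z+\pi Ve\,y.$$
The other two roots have smaller real part than $k$. So for $x\ge x'$ the homogeneous propagator for $z$ is bounded by
$$C\exp\Big(-4\delta(x-x')+C\int_{x'}^x|V|\Big)\le C'e^{-3\delta(x-x')}.$$
Solve for $z$ from $-\infty$ and impose $y(-\infty)=1$. This gives a Volterra equation for $y$, whose kernel is bounded by the integrable function
$$C|V(x')|\int_{x'}^\infty|V(x'')|e^{-3\delta(x''-x')}dx''.$$
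Iteration and Young's inequality give (1). Rows are treated in the same way.

If $\eta(k)$ annihilates a column, that column has $|y|=o(|z|)$ at $+\infty$. The equation for $z$ then gives (2). A column as in (3) is annihilated by all the rows in (2), which proves (3).

Finally, Lemma 2.2 gives $\mathcal F(x,t)\mathcal F(x,0)^{-1}\to e^{tA_0^2}$ as $|x|\to\infty$. So the time evolution preserves the normalizations. ∎

We write $\psi(k)$ for the first entry of $\Psi(k)$ and $\chi(k)$ for the last entry of $\eta(k)$. The *Weyl functions* are
$$\varphi=\psi_x/\psi,\qquad \tilde\varphi=-\chi_x/\chi.$$
The first satisfies the Riccati equation
$$\varphi''+3\varphi\varphi'+\varphi^3+P\varphi+R=k^3-3k.\tag{3.2}$$
Put $\nu=\varphi-k$ and $\mathcal M=\partial_x^2+3k\partial_x+3k^2-3$. Then (3.2) reads
$$\mathcal M\nu=-3kq-R-\mathcal N,\qquad \mathcal N=3\nu\nu'+\varrho_k,\qquad \varrho_k=3\nu(k\nu+q)+\nu^3.\tag{3.3}$$
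Let $\nu_1=-\mathcal M^{-1}(3kq+R)$.

**Lemma 3.2.** *For real $k$ with $|k|$ large in terms of $\|U(t)\|_X$, none of $\psi(k;x)$, $\chi(k;x)$, $a(k)$ vanishes. Moreover $\nu\in H^2$, and*
$$\|\varrho_k-3(k\nu_1^2+q\nu_1)+k^{-3}q^3\|_{L^1}\le Ck^{-4}.\tag{3.4}$$

*Proof.* The symbol of $\mathcal M$ has modulus comparable to $k^2+\xi^2$. Hence $\|\nu_1\|_{H^1}+\|k\nu_1+q\|_2\le C/|k|$. On the ball $\|\nu-\nu_1\|_{H^1}\le k^{-2}$ we have $\|\mathcal N\|_2\le Ck^{-2}$, and $\mathcal N:H^1\to L^2$ has bounded Lipschitz constant.

So (3.3) has a solution by contraction, with $\|\nu-\nu_1\|_2\le Ck^{-4}$. This gives (3.4). By Lemma 3.1(3), $\exp(kx+\int_0^x\nu)$ is a multiple of $\psi(k)$. By Lemma 3.1(2), $a(k)\ne0$. For $\chi$, replace $(k,r)$ by $(-k,-r)$. ∎

In particular, the zeros of $a$ are discrete in $D_\pm$. For the middle root, define
$$\Psi(k_2)=e^{6t}\eta(k_1)\times\eta(k_3),\qquad\eta(k_2)=e^{-6t}\Psi(k_1)\times\Psi(k_3),\qquad a(k_2)=a(k_1)a(k_3).$$
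These are column and row solutions, because $\det\mathcal F=e^{6t}$. They satisfy the bounds of Lemma 3.1(1), and $m,\tilde m$ have $t$-independent limits at $\pm\infty$.

Letting $x\to\pm\infty$ shows that $\eta(k_i)\Psi(k_j)=0$ for $i\ne j$. Hence $\eta(k_2)\Psi(k_2)=a(k_2)$. Therefore
$$\Pi(k)=\Psi(k)\eta(k)/a(k)$$
is a rank-one projection, meromorphic off $\Sigma$, and $\sum_j\Pi(k_j)=\mathrm{Id}$. If $a(k)\ne0$, the identity $\tilde mm=a$ bounds $|m|$ and $|\tilde m|$ from below.

**Definition.** A *limit profile* is a weak limit $U^\infty$ of $U(x_n+\cdot,t_n)$, where $t_n\to\infty$ and $\sup_n\|U(t_n)\|_X<\infty$. Put $T_n=|x_n|+t_n$. Passing to a subsequence, assume $(x_n,t_n)/T_n\to(x_*,t_*)$, and set
$$\theta(k)=kx_*+k^2t_*,\qquad\sigma=x_*/t_*\in[-\infty,\infty].$$
By (3.1), $\Theta(k;x_n,t_n)/T_n\to\theta(k)$. The superscript $\infty$ marks objects built from the datum $U^\infty$.

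**Lemma 3.3.** *If $k\notin\Sigma$ and $a(k)\ne0$, then $a^\infty(k)\ne0$. Every subsequential limit of $m(k;x_n,t_n)$ is a nonzero multiple of $\Psi^\infty(k;0)$, and likewise for rows. Also $\Pi(k;x_n,t_n)\to\Pi^\infty(k;0)$, locally uniformly in such $k$.*

*Proof.* A subsequential limit is nonzero. It generates a solution of the ODE for $U^\infty$ that is $O(\exp(x\operatorname{Re}k+C|x|^{1/2}))$. For $k\in D_\pm$, apply Lemma 3.1(3) and pass to the limit in $\tilde mm=a$. For $k\in D_0$, take cross products. ∎

## 4. Positivity of limit profiles

**Proposition 4.1.** *For every limit profile and every $x$, the functions $\varphi^\infty(\cdot;x)$ and $\tilde\varphi^\infty(\cdot;x)$ are holomorphic, with positive imaginary part, on $\{\operatorname{Im}k>0\}\setminus\Sigma$.*

*Proof.* By the open mapping theorem, it suffices to treat $k$ with $a(k)\neq0$. Fix such a $k$ and a constant $\zeta\ne0$, and let $h=\operatorname{Im}(\zeta\psi(k))$. Since $\lambda$ is not real, no nonzero solution of the ODE is real. So Sturm's theorem applies to $h$ and to the limits of $h$ taken below.

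We first show that *$h$ has no multiple zeros at large times.*

For large $\pm x$, locally uniformly in $t$, the function $\zeta\psi$ has a continuous argument $\vartheta_\pm(x,t)$ with $\partial_x\vartheta_\pm>0$. The difference $\vartheta_\pm-\operatorname{Im}\Theta$ has a $t$-independent limit at $\pm\infty$. For large $L$ with $h(\pm L,t)\ne0$, put
$$Z(t)=\#\{|x|<L:h(x,t)=0\}-\lfloor\vartheta_+(L,t)/\pi\rfloor+\lfloor\vartheta_-(-L,t)/\pi\rfloor.$$
This integer does not depend on $L$. By Sturm's theorem it is nonincreasing, and it drops at every multiple zero. So it suffices to bound $Z(t_n)$.

At time $t_n$ we have $|m|\ge c$ and $\|z\|_{H^1}\le C$. Thus, outside a bounded number of unit intervals, $|z|$ is small, $|y|\ge c'$ and $\operatorname{Im}\varphi>0$. Also $y$ has bounded variation. So on each complementary interval, the number of zeros equals $\pi^{-1}$ times the increment of $\operatorname{Im}\Theta$, up to $O(1)$.

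The number of zeros in any unit interval $[b_n,b_n+1]$ at time $t_n$ is also bounded. Indeed, along a subsequence,
$$e^{-\operatorname{Re}\Theta(b_n,t_n)}h(b_n+x,t_n+t)$$
converges for small $|t|$, together with its $x$-derivative, to a nontrivial solution of a heat equation. Choose a rectangle around $[0,1]\times\{0\}$ such that this limit has no zeros on the vertical sides and only simple zeros on the horizontal sides. Sturm's theorem then bounds the count for large $n$.

Adding these counts gives $Z(t_n)=O(1)$, which proves the claim.

Now take a subsequence along which $e^{-\operatorname{Re}\Theta(x_n,t_n)}\psi(x_n+x,t_n+t)$ converges to a function $\psi^\sharp$. By Lemma 3.3, $\psi^\sharp(\cdot,0)$ is a nonzero multiple of $\psi^\infty(k)$. Suppose that $\operatorname{Im}(\overline{\psi^\infty}\psi^\infty_x)$ vanishes at some $x_0$. Then, for some $\zeta\ne0$, $\operatorname{Im}(\zeta\psi^\sharp)$ has a multiple zero at $(x_0,0)$.

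Enclose this point in a rectangle as above. There are strictly fewer zeros on its top than on its bottom. For large $n$, the same holds for $h$ on the translated rectangles. So $h$ has multiple zeros at arbitrarily large times, a contradiction.

Hence $\psi^\infty\neq0$ and $\operatorname{Im}\varphi^\infty\ne0$ everywhere. Since $\varphi^\infty\to k$ as $|x|\to\infty$, the sign is positive.

The same proof applies to $\overline{\chi(k)}$, which solves the backward heat equation. The corresponding $Z$ is nondecreasing, and our bound on $Z(t_n)$ was two-sided. ∎

**Lemma 4.2.** *The zeros of $a^\infty$ in $D_+$ lie in $(1,2]$, and the largest one, if there is one, is simple. For real $k>2$, $\psi^\infty(k;\cdot)$ and $\chi^\infty(k;\cdot)$ are positive. The reflected statements hold in $D_-$.*

*Proof.* We drop the superscript. For nonreal $k\in D_+$,
$$\psi(k;x_2)=\psi(k;x_1)\exp\int_{x_1}^{x_2}\varphi,$$
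so $\psi(k;x)\neq0$. As $x\to+\infty$, $e^{-\Theta}\psi\to a/\lambda'$. By Hurwitz's theorem, $a$ has no nonreal zeros.

Let $n(k,x)$ count the zeros of $\psi(\cdot;x)$ in $(k,\infty)$, with multiplicity. It is finite by Lemma 3.2. For $x_1<x_2$, the function $\operatorname{Im}\int_{x_1}^{x_2}\varphi$ is nonnegative above the real axis and vanishes for large real $k$. Its boundary value at a generic $k>1$ is $\pi(n(k,x_2)-n(k,x_1))$. So $n$ is nondecreasing in $x$.

Let $k_0$ be the largest zero of $a$, or $1$ if there is none. For $k>k_0$ we have $n(k,x)=0$ for large $x$, hence for all $x$. Thus $\psi(k;\cdot)>0$ for $k>k_0$. In the same way, letting $x\to-\infty$, we get $\chi(k;\cdot)>0$.

Suppose $k_0>1$. Then $\psi(k_0),\chi(k_0)\ge0$. The identity
$$\partial_x[\eta(k_0)\Psi(k)]=(\lambda(k)-\lambda(k_0))\chi(k_0)\psi(k),$$
its counterpart with $k,k_0$ exchanged, and Lemma 3.1(2) give, for $k>k_0$,
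$$\frac{[\eta(k_0)\Psi(k)+\eta(k)\Psi(k_0)]_{x=0}}{\lambda(k)-\lambda(k_0)}=\int_{-\infty}^0\chi(k_0)\psi(k)+\int_0^\infty\chi(k)\psi(k_0).$$
Fatou's lemma gives $a'(k_0)\ge\lambda'(k_0)\int\chi(k_0)\psi(k_0)>0$. So $k_0$ is simple.

Finally, suppose $k_0>2$. Since $\eta(k_0)\Psi(k_0)=0$, normalized translates of $\Psi(k_0)$ toward $+\infty$ converge, along a subsequence, to a nonzero real free solution annihilated by $\tilde e$. Its first entry is $\operatorname{Re}(Ce^{k'x})$ with $k'$ nonreal, so it changes sign. This contradicts $\psi(k_0)\ge0$. ∎

## 5. Limit profiles are reflectionless

**Proposition 5.1.** *For each $x$, the functions $\varphi^\infty(\cdot;x)$ and $\tilde\varphi^\infty(\cdot;x)$ extend holomorphically across $\Sigma\setminus\{\pm1\}$.*

*Proof.* By reflection it suffices to treat the right branch, where $\lambda<-2$. For $\omega$ near $(0,\infty)$ put
$$k_1=-2\sqrt{1+\omega^2/3},\qquad k_2=-\tfrac12k_1+i\omega,\qquad k_3=-\tfrac12k_1-i\omega.$$
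For $\operatorname{Im}\omega>0$ this agrees with our labelling. We have $\theta(k_2)-\theta(k_3)=i\Omega(\omega)$, where
$$\Omega(\omega)=2\omega(x_*-k_1t_*)$$
is nonconstant and real on the real axis. Fix $\omega_0>0$ with $a(k_1)\ne0$ and $\Omega'(\omega_0)\ne0$. This excludes only a discrete set. We pass to subsequences freely.

**Step 1: reduction to second order.** Let $\chi=\chi(k_1;x,t_n)$. At $\omega_0$ we have $e^{\Theta(k_1)}\chi\ge c>0$ for all $x$ and all $n\ge n_0$. Otherwise Lemma 3.3 would give a limit profile whose $\chi^\infty(k_1)$ has a zero, contradicting Lemma 4.2.

By Cauchy's estimates, $\operatorname{Re}(e^{\Theta(k_1)}\chi)\ge c/2$ on a fixed disc $|\omega-\omega_0|\le4\rho$. On this disc, put $s=\chi'/\chi$. By Lemma 3.1(1), $s+k_1$ and $s'=\chi''/\chi-s^2$ are bounded in $H^1$.

A column solution annihilated by $\eta(k_1)$ satisfies $\psi''-s\psi'+(s'+s^2+P)\psi=0$. So $w=e^{-3t_n}\chi^{-1/2}\psi$ solves
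$$w''+(\omega^2+2\omega p_n)w=0,\qquad \omega^2+2\omega p_n=P+\tfrac32s'+\tfrac34s^2.$$
Here $p_n$ is holomorphic in $\omega$, real for real $\omega$, and uniformly bounded in $H^1$. Define $Y=(\alpha,\beta)$ by $w=\alpha+\beta$ and $w'=i\omega(\alpha-\beta)$. Then
$$\alpha'=i\omega\alpha+ip_n(\alpha+\beta),\qquad\beta'=-i\omega\beta-ip_n(\alpha+\beta),\tag{5.1}$$
$$(|\alpha|^2-|\beta|^2)'=-2\operatorname{Im}\omega\,|Y|^2-2\operatorname{Im}p_n\,|\alpha+\beta|^2.\tag{5.2}$$

The cross product of two such columns is a constant multiple of $e^{6t}\eta(k_1)$. So the matrices carrying $Y$ from $(x,t_n)$ to $(x',t_{n'})$ have determinant $1$. They are holomorphic on the disc. For real $\omega$, they commute with $Y\mapsto Y^\dagger=(\bar\beta,\bar\alpha)$ and preserve $|\alpha|^2-|\beta|^2$. Let $\mathcal T_n(x,x')$ be the matrix from $x'$ to $x$ at time $t_n$.

Put $p_n^\sharp(x)=C\big(\oint_{|\omega-\omega_0|=4\rho}|p_n|^2|d\omega|\big)^{1/2}$. This function is bounded in $H^1$. For suitable $C$, Cauchy's formula gives $|\operatorname{Im}p_n|\le p_n^\sharp|\operatorname{Im}\omega|$ when $|\omega-\omega_0|\le3\rho$. The set $\{p_n^\sharp>\frac14\}$ is covered by a bounded number of intervals $[b_{nj}-1,b_{nj}+1]$. Call an interval *quiet* if $p_n^\sharp\le\frac14$ on it.

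**Step 2: a sum rule.** Let $I=[\omega_0-\rho,\omega_0+\rho]$. Following the idea of Deift and Killip [5], we show that
$$\int_I\log\|\mathcal T_n(x,x')\|\,d\omega\le C\quad\text{uniformly in }n,x,x'.\tag{5.3}$$
The matrices are bounded across intervals of bounded length, so we may assume $[x,x']$ is quiet.

Take $Y(x')=(1,0)$ and $\operatorname{Im}\omega\ge0$. By (5.2), $f=\beta/\alpha$ satisfies $|f|<1$ on $[x,x']$. Since $f'=-2i\omega f-ip_n(1+f)^2$ and $f(x')=0$, Young's inequality gives $\|f\|_{L^2(x,x')}\le C/\operatorname{Im}\omega$. So the holomorphic function $\Xi(\omega)=\int_x^{x'}p_nf$ is bounded by $C/\operatorname{Im}\omega$. For real $\omega$, (5.1) gives
$$\operatorname{Im}\Xi=\log|\alpha(x)|=-\tfrac12\log(1-|f(x)|^2)\ge0.$$

Integrate $(4\rho^2-(\omega-\omega_0)^2)\,\Xi$ around the upper half-disc of radius $2\rho$. The weight is $O(\operatorname{Im}\omega)$ on the arc, so
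$$\int_I-\log(1-|f(x)|^2)\,d\omega\le C.\tag{5.4}$$
For real $\omega$, $\|\mathcal T_n(x,x')\|\le2|\alpha(x)|$. This proves (5.3).

**Step 3: bounded Weyl data.** For $\operatorname{Im}\omega>0$, let $Y^+$ and $Y^-$ come from $\Psi(k_2)$ and $\Psi(k_3)$. They decay exponentially at $+\infty$ and $-\infty$, respectively.

Fix $K$ large, and then $\ell\gg e^{2K}$. Define
$$\Lambda_n(\omega)=\sum_j\frac1\ell\int_{b_{nj}}^{b_{nj}+\ell}\log\|\mathcal T_n(x,b_{nj})\|\,dx\ \ge0.$$
These functions are bounded and equi-Lipschitz, so we may assume $\Lambda_n\to\Lambda$ uniformly. By (5.3), $\Lambda<K$ on $I$ outside a set of measure $C/K$. Fix an interior point of $I$ where $\Lambda<K$. Let $\Delta$ be a small upper half-disc centered there, on which $\Lambda_n\le K$ for large $n$.

For $\omega\in\Delta$ and any solution $Y$, Jensen's inequality gives
$$\int_{b_{nj}-1}^{b_{nj}+1}p_n^\sharp|Y|^2\le C|Y(b_{nj})|^2\le\frac{Ce^{2K}}\ell\int_{b_{nj}}^{b_{nj}+\ell}|Y|^2.$$
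Choose $x_n'$ at distance greater than $\ell+1$ from all the $b_{nj}$, with $x_n'-x_n$ bounded and convergent. On either half-line ending at $x_n'$, we get $\int p_n^\sharp|Y|^2\le\frac13\int|Y|^2$.

Integrating (5.2) over these half-lines shows that
$$f_n=\frac{\beta^+}{\alpha^+}(x_n',t_n),\qquad g_n=\frac{\alpha^-}{\beta^-}(x_n',t_n)$$
are holomorphic on $\Delta$, with modulus less than $1$. We may assume $f_n\to f$ and $g_n\to g$.

By Lemma 3.3, $(1,f)$ and $(g,1)$ represent the lines spanned by $\Psi^\infty(k_2)$ and $\Psi^\infty(k_3)$, for all but a discrete set of $\omega$. These lines are distinct. So $H_n=1-f_ng_n$, which has positive real part, converges to $H=1-fg\not\equiv0$.

**Step 4: the conserved reflection coefficient.** We normalize $Y^\pm$ at the fixed time $t_{n_0}$. Require $\alpha^+=1$ at the endpoint of a quiet right half-line, and $\beta^-=1$ at the endpoint of a quiet left half-line. By (5.2), $Y^\pm$ are then bounded holomorphic functions on $\Delta$ at each point $(x,t_n)$.

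On the diameter, the quantities
$$d_+=|\alpha^+|^2-|\beta^+|^2,\qquad d_-=|\beta^-|^2-|\alpha^-|^2,\qquad\mathcal W=\alpha^+\beta^--\beta^+\alpha^-$$
are bounded and independent of $x$ and $n$.

Moreover, $\log d_\pm$ are integrable. Indeed, let $x'\to\infty$ in Step 2. By (5.2), the solutions used there, normalized by $\alpha(x)=1$, converge to the unique square-integrable solution, which is $Y^+$. Their boundary values converge weakly. So (5.4) passes to the limit by convexity. The same argument applies to $d_-$.

On the diameter write $Y^-=b\,(\kappa Y^++(Y^+)^\dagger)$. The coefficients $b$ and $\kappa$ are independent of $x$ and $n$, and
$$\mathcal W=bd_+,\qquad1-|\kappa|^2=d_+d_-/|\mathcal W|^2.$$
Put $\alpha_n=\alpha^+(x_n',t_n)$. Since $\mathcal W=\alpha^+\beta^-H_n$ at $(x_n',t_n)$, we obtain
$$\frac1{H_n}=\frac{|\alpha_n|^2+\kappa f_n\alpha_n^2}{d_+},\qquad\frac{g_n}{H_n}=\frac{\bar f_n|\alpha_n|^2+\kappa\alpha_n^2}{d_+}.\tag{5.5}$$
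In particular,
$$(1-|\kappa|)\,|\alpha_n|^2/d_+\le\operatorname{Re}(1/H_n),\qquad|\alpha_n^2H_n|\le C/d_-.\tag{5.6}$$

**Step 5: the reflected terms vanish in the limit.** Assume $\Omega'(\omega_0)>0$, so that $\operatorname{Im}\Omega>0$ on $\Delta$ when $\rho$ is small. In the other case, exchange $(Y^+,\alpha,f)$ and $(Y^-,\beta,g)$.

Let $\mathcal O$ be a bounded outer function whose modulus on the diameter is $d_-/C$. Put $F_n=\mathcal O\alpha_n^2H_n$. By (5.6), $|F_n|\le1$ on the diameter. By (2.4), $|F_n|\le e^{CT_n}$ on $\Delta$. For fixed $\omega\in\Delta$, Lemma 3.1 and the identity $\sum_j\Theta(k_j)=6t$ give
$$|\alpha_n|^2\le C(\omega)\exp\operatorname{Re}\big(\Theta(k_2)-\Theta(k_3)\big)(x_n',t_n)=\exp\big(-T_n\operatorname{Im}\Omega+o(T_n)\big).$$
So Lemma 2.3 applies. After halving $\Delta$, the functions $F_n$ are uniformly bounded and tend to $0$.

Fix $\varepsilon\in(0,1)$. Smirnov's theorem [6] bounds a function with positive real part in every Hardy space of exponent less than $1$, in terms of its value at one point. Hence $H_n^{\varepsilon-1}$ is bounded in the Hardy space of exponent $1+\varepsilon$ on $\Delta$. In that space, bounded pointwise convergence implies weak convergence of boundary values, with respect to harmonic measure.

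Let $\mathcal S$ be a subset of the diameter on which $d_\pm$ and $1-|\kappa|$ are bounded below. Put $\Upsilon_n=f_n|\alpha_n|^2/d_+$. By (5.6) and the positivity of the harmonic function $\operatorname{Re}(1/H_n)$, the sequence $\Upsilon_n$ is bounded in $L^1(\mathcal S)$. By (5.5),
$$g_nH_n^{\varepsilon-1}=\bar\Upsilon_nH_n^\varepsilon+\frac{\kappa}{d_+\mathcal O}F_nH_n^{\varepsilon-1},\qquad f_nH_n^{\varepsilon-1}=\Upsilon_nH_n^\varepsilon+\frac{\kappa}{d_+\mathcal O}f_n^2F_nH_n^{\varepsilon-1}.$$
The last term in each identity tends weakly to $0$ on $\mathcal S$. Subtract the conjugate of the second identity from the first, and use $|\operatorname{Im}H_n^\varepsilon|\le C\varepsilon$. In the limit,
$$\big\|gH^{\varepsilon-1}-\overline{fH^{\varepsilon-1}}\big\|_{L^1(\mathcal S)}\le C_{\mathcal S}\,\varepsilon.$$

Let $\varepsilon\to0$, and exhaust the diameter by such sets $\mathcal S$. We get $g/H=\overline{f/H}$ a.e. This gives $|f|=|g|$ and $g(1+|f|^2)=\bar f(1+|g|^2)$. Hence $g=\bar f$ a.e.

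**Step 6: continuation.** Thus the lines spanned by $\Psi^\infty(k_2)$ and $\Psi^\infty(k_3)$ have complex conjugate boundary values. This holds at every $x$, because the transfer matrices are real. Taking cross products with the real vector $\Psi^\infty(k_1)$ gives the same for rows.

Since $K$ and $\omega_0$ were arbitrary, for each $x$ we have
$$\varphi^\infty(k_3)=\overline{\varphi^\infty(k_2)},\qquad\tilde\varphi^\infty(k_3)=\overline{\tilde\varphi^\infty(k_2)}\qquad\text{for a.e. }\omega>0.\tag{5.7}$$

By Proposition 4.1, $d=\varphi^\infty(k_2)-\varphi^\infty(k_3)$ has positive imaginary part for $\operatorname{Im}\omega>0$. Its argument is a bounded harmonic function with boundary value $\pi/2$ a.e. So $\log d$ extends across $(0,\infty)$ by reflection.

The imaginary part of $\varphi^\infty(k_2)+\varphi^\infty(k_3)$ is bounded in modulus by $\operatorname{Im}d$, and it vanishes a.e. on the axis. So this sum also extends. Thus $\varphi^\infty$ is continuous up to $\Sigma\setminus\{\pm1\}$ from each side. Since $\varphi^\infty(\bar k)=\overline{\varphi^\infty(k)}$, (5.7) says that the two boundary values agree. Morera's theorem gives the extension, and $\tilde\varphi^\infty$ is treated in the same way. ∎

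## 6. Classification of limit profiles

Put $\mathsf p_\sigma(k)=k^2+\sigma k+\sigma^2-3$, so that $\lambda(k)-\lambda(\sigma)=(k-\sigma)\mathsf p_\sigma(k)$.

**Lemma 6.1.** *If $\Pi^\infty$ has a pole at $k_0\notin\Sigma$, then $|\sigma|<2$, $\mathsf p_\sigma(k_0)=0$, and the pole is simple.*

*Proof.* By Lemma 4.2, $k_0\in[-2,2]\setminus\{\pm1\}$. So $\lambda$ is a local coordinate near $k_0$, and all roots at $\lambda_0=\lambda(k_0)$ are real. Suppose $\theta(k')\ne\theta(k_0)$ for both of the other roots $k'$.

Work at $(x,t)=(0,0)$, for $\lambda$ near $\lambda_0$. Let $\Pi_0$ be the projection of the root near $k_0$. Let $\Pi_-$ and $\Pi_+$ be the sums of the other projections for which $\theta(k')<\theta(k_0)$ and $\theta(k')>\theta(k_0)$, respectively. These three matrices are meromorphic near $\lambda_0$. This includes the case $k_0=\pm2$, where the other two roots belong to the same group and their sum is $\mathrm{Id}-\Pi_0$.

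The flag $\operatorname{ran}\Pi_-\subset\operatorname{ran}(\Pi_-+\Pi_0)$ extends holomorphically to $\lambda_0$. Choose a holomorphic frame adapted to it. Let $\widehat\Pi$ be the coordinate projection onto the frame vector added at the second stage. Then $\widehat\Pi$ is holomorphic, and $\mathcal R=\widehat\Pi-\Pi_0$ is strictly triangular:
$$\mathcal R=\Pi_-\mathcal R\Pi_0+\Pi_-\mathcal R\Pi_++\Pi_0\mathcal R\Pi_+.$$

Let $\mathcal F_n=\mathcal F(x_n,t_n)$. For almost every $\lambda$ near $\lambda_0$, the matrix $\mathcal F_n\mathcal R\mathcal F_n^{-1}$ is a fixed linear combination of terms $\Psi(k_i)\eta(k_j)(x_n,t_n)$ with $\operatorname{Re}\theta(k_i)<\operatorname{Re}\theta(k_j)$. It is therefore exponentially small in $T_n$.

Multiply by a power of $\lambda-\lambda_0$ to remove the pole of $\mathcal R$, and apply (2.4) and Lemma 2.3. We get $\mathcal F_n\mathcal R\mathcal F_n^{-1}\to0$ uniformly on a small circle about $\lambda_0$. On that circle, the holomorphic functions $\mathcal F_n\widehat\Pi\mathcal F_n^{-1}$ converge uniformly to $\Pi^\infty$. So $\Pi^\infty$ has no pole at $k_0$, a contradiction.

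Hence $\theta(k')=\theta(k_0)$ for another root $k'\ne k_0$. This means that $t_*>0$ and that $\sigma=-(k_0+k')$ is the third root. So $\mathsf p_\sigma(k_0)=0$ and $12-3\sigma^2=(k_0-k')^2>0$.

Each of $D_\pm$ contains at most one zero of $\mathsf p_\sigma$. So poles in $D_\pm$ are simple, by Lemma 4.2. The identity $\sum_j\Pi^\infty(k_j)=\mathrm{Id}$ gives the same in $D_0$. ∎

**Proposition 6.2.** *Every nonzero limit profile is a translate of $S_\sigma$, with $|\sigma|<2$. The zeros of $a^\infty$ in $D_\pm$ are then exactly the zeros of $\mathsf p_\sigma$ outside $[-1,1]$.*

*Proof.* We drop the superscript and fix $x$.

*Expansion at infinity.* By Sections 4 and 5, $\varphi$ and $\tilde\varphi$ are holomorphic on $\mathbb C\setminus[-2,2]$ and map the upper half-plane into itself. By the Herglotz representation, they have at most a simple pole at infinity. Their Laurent coefficients are locally bounded in $x$, by Harnack's inequality.

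Substituting the Laurent series into (3.2) and its adjoint, in the sense of distributions, gives
$$\varphi=k-\frac qk+\frac{q_x-r}{2k^2}+O(k^{-3}),\qquad\tilde\varphi=k-\frac qk-\frac{q_x+r}{2k^2}+O(k^{-3}).\tag{6.1}$$
Since the leading coefficient is $1$, the Herglotz representation also gives $\operatorname{Im}\varphi,\operatorname{Im}\tilde\varphi\ge\operatorname{Im}k$ in the upper half-plane.

*A meromorphic function.* Let $\Gamma=\psi\chi/a$ be the $(1,3)$ entry of $\Pi$, so that $\sum_j\Gamma(k_j)=0$. With subscripts denoting evaluation at the roots,
$$\frac{\eta_j\Psi_i}{\chi_j\psi_i}=\frac{\psi_i''}{\psi_i}+\frac{\chi_j''}{\chi_j}+P+\varphi_i\tilde\varphi_j.$$
The left side is $1/\Gamma(k_i)$ if $i=j$, and $0$ otherwise. An alternating sum of four of these identities gives
$$1/\Gamma(k_i)=(\varphi_i-\varphi_j)(\tilde\varphi_i-\tilde\varphi_l)\qquad\text{whenever }\{i,j,l\}=\{1,2,3\}.\tag{6.2}$$
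Hence $\Gamma$ is meromorphic on $\mathbb C\setminus\{\pm1\}$.

Taking $i=2$ gives $|\Gamma(k)|\le|\operatorname{Im}k|^{-2}$ on $\overline{D_0}$. So $\Gamma$ has no poles on $\Sigma\setminus\{\pm1\}$, and Lemma 6.1 describes all its poles.

*The points $\pm1$.* For $k$ near $1$, the other roots are $k'$ and $k_1$, where
$$k'-1\sim-(k-1),\qquad|\operatorname{Im}k'|\asymp|\operatorname{Im}k|,\qquad|k_1+2|\asymp|k-1|^2.$$
One of $k,k'$ lies in $\overline{D_0}$, and $\Gamma$ has at most a simple pole at $-2$. So the identity $\Gamma(k)+\Gamma(k')=-\Gamma(k_1)$ gives $|\Gamma(k)|\le C|\operatorname{Im}k|^{-2}$ near $1$.

The mean value inequality for $\log|\Gamma|$, on discs of radius $|k-1|/2$, improves this to $C|k-1|^{-2}$. Thus $\Gamma$ has at most a double pole at $1$. By the same identity, the coefficient of $(k-1)^{-2}$ vanishes unless $-2$ is a pole. In that case $\sigma=1$ and $\mathsf p_\sigma(1)=0$. The point $-1$ is symmetric.

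*Conclusion.* Let $G=(3k^2-3)\Gamma$. We have shown that $G$ is entire if $|\sigma|\ge2$, and that $\mathsf p_\sigma G$ is entire if $|\sigma|<2$.

For large $k$, the other roots are $e^{\pm2\pi i/3}k+O(1/k)$. So (6.1) and (6.2) give
$$G=1+\frac q{k^2}+\frac r{k^3}+O(k^{-4}).$$
By Liouville's theorem, $q=r=0$ if $|\sigma|\ge2$. If $|\sigma|<2$, then
$$G=1+q/\mathsf p_\sigma,\qquad r=-\sigma q.\tag{6.3}$$

For small $|t|$, the sequence $(x_n,t_n+t)$ has the same $\sigma$. So the solution with datum $U^\infty$ satisfies $r=-\sigma q$ on a time interval. Then (2.1) gives
$$(4-\sigma^2)q-\tfrac13q_{xx}-2q^2=0,$$
whose nonzero $H^1$ solutions are the translates of $q_\sigma$. The statement about $a^\infty$ follows from (6.3), evaluated at a point where $\psi\chi\ne0$. ∎

By Lemma 3.3, each zero of $a^\infty$ is a zero of $a$. The larger modulus of the two zeros of $\mathsf p_\sigma$ is $\frac12\big(|\sigma|+\sqrt{12-3\sigma^2}\big)\in(1,2]$. Since the zeros of $a$ are discrete in $D_\pm$, **the speeds of nonzero limit profiles have no accumulation point in $(-2,2)$.**

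## 7. Proofs of the main results

### Boundedness

Return briefly to the original variables. Let $t_n\to\infty$ with $\|\mathbf u(t_n)\|_X^2\to M<\infty$. We use the profile decomposition for bounded sequences in $H^1(\mathbb R)$ [7, 9]. Along a subsequence, it gives weak limits $u^j$ of translates of $u(t_n)$ such that
$$\sum_j\|u^j\|_{H^1}^2\le M,\qquad\int u(t_n)^3\to\sum_j\int(u^j)^3.$$
By Proposition 6.2, each nonzero $u^j$ is a soliton. Also
$$\int Q_c^3=\int\big(Q_c'^2+(1-c^2)Q_c^2\big)\le\|Q_c\|_{H^1}^2.$$
Therefore $E\ge\frac12M-\frac13M$.

So every finite limit point of $\|\mathbf u(t)\|_X^2$ is at most $6E$. Lemma 2.1 shows that a finite limit point exists. Since the norm is continuous in time, $\limsup\|\mathbf u(t)\|_X^2\le6E$.

### Compactness in frequency

We use the variables $(q,r)$ again. The argument follows the use of conserved spectral quantities in [10] and, for small Boussinesq data, in [8].

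Let $k$ be real with $|k|$ large, and put $\mu=\nu'+2k\nu+\nu^2+2q$. The heat equation gives $\nu_t=\mu_x$. Differentiating (3.3) and using (2.1), we find that the linear terms cancel:
$$\partial_t\varrho_k=\partial_x\big[(\partial_x+2k)\mathcal N-\mathcal M(\nu^2)-3\nu\mu_x+3q^2\big].\tag{7.1}$$
For fixed $k$, the functions $\varrho_k$, $\mathcal N$, $\nu^2$, $\nu\mu_x$ and $q^2$ are bounded in $L^1$, uniformly in time. In particular, $\int\varrho_k$ is conserved.

Define
$$\mathsf e(U)=\tfrac12\big(r^2+4q^2+\tfrac13q_x^2\big),\qquad\hat{\mathsf e}(U)=\tfrac12\big(|\hat r|^2+(4+\tfrac13\xi^2)|\hat q|^2\big).$$
By Plancherel's theorem, the part of $\int(k\nu_1^2+q\nu_1)$ that is odd in $k$ equals $\frac{9k}2\int\hat{\mathsf e}\,|\widehat{\mathcal M}|^{-2}d\xi$, where
$$|\widehat{\mathcal M}|^2=(3k^2-3)^2+(3k^2+6)\xi^2+\xi^4.$$
Put $w_k=1-(3k^2-3)^2|\widehat{\mathcal M}|^{-2}\in[0,1]$. Then (3.4) gives, uniformly in time,
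$$\int\big(\mathsf e(U)-\tfrac23q^3\big)-\frac{k^3}3\int(\varrho_k-\varrho_{-k})=\int w_k\,\hat{\mathsf e}(U)\,d\xi+O(1/k).\tag{7.2}$$
The left side is conserved. At $t=0$, the right side tends to $0$ as $k\to\infty$. Since $w_k\ge\frac14$ for $|\xi|\ge k$,
$$\lim_{k\to\infty}\ \sup_{t\ge0}\int_{|\xi|\ge k}\hat{\mathsf e}(U(t))\,d\xi=0.\tag{7.3}$$
Consequently, convergence to limit profiles is strong in $H^1\times L^2$ on compact sets.

### The trajectories and (1.2)

Metrize the weak topology on a ball containing the orbit. Let $S_\sigma$ be a limit profile. Since the speeds are discrete, $S_\sigma$ has a small closed weak neighborhood $\mathcal V$, not containing $0$, in which it is the only limit profile with $\langle q,q_\sigma'\rangle=0$. Consider the set
$$\{(y,t):\ U(y+\cdot,t)\in\mathcal V,\ \ \langle q(y+\cdot,t),q_\sigma'\rangle=0\}.$$
It is closed, and it is bounded over compact time intervals. Along it, $U(y+\cdot,t)\rightharpoonup S_\sigma$ as $t\to\infty$.

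By the implicit function theorem, for large $t$ this set is a finite union of disjoint $C^1$ graphs $y=x_j(t)$. On each graph,
$$x_j'=-\frac{\langle r(x_j+\cdot),q_\sigma''\rangle}{\langle q(x_j+\cdot),q_\sigma''\rangle}\to\sigma.$$

List the graphs for all speeds, with $|\sigma_j|$ nondecreasing. Distinct graphs diverge from each other, because a limit profile is a single soliton and the implicit function is locally unique. Every sequence with a nonzero limit profile has a subsequence at bounded distance from one graph. In the original variables $\|Q_c\|_2^2=6(1-c^2)^{3/2}$, so the norm bound gives $\sum_j(1-c_j^2)^{3/2}\le E$.

For finite $J$, put $U_J=U-\sum_{j\le J}S_{\sigma_j}(\cdot-x_j(t))$. Every weak limit of translates of $U_J(t)$, as $t\to\infty$, is zero or a translate of some $S_{\sigma_j}$ with $j>J$. By (7.3),
$$\limsup_{t\to\infty}\ \sup_y\|U_J(t)\|_{H^1\times L^2(y,y+1)}\le\sup_{j>J}\|S_{\sigma_j}\|_X.\tag{7.4}$$
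The right side is zero if $J=N<\infty$. If $N=\infty$, it tends to zero as $J\to\infty$.

### The light cone and (1.3)

Let $b=\zeta^2$ with $\zeta\in C_c^\infty(-2,2)$. Take $J$ such that $\sigma_j\notin\operatorname{supp}b$ for $j>J$. We show that
$$\mathcal E(t):=\int b(x/t)\,\mathsf e(U_J)\,dx\to0.\tag{7.5}$$
The first component of $U_J$ tends uniformly to $0$ on the support of $b(x/t)$.

As in [15], we localize the momentum. Put $\mathcal P_b(t)=\int\big(\int_{-2}^{x/t}b\big)\,qr\,dx$. Then
$$-t\,\mathcal P_b'=\int b(x/t)\Big(\tfrac12r^2+\tfrac xt\,qr+2q^2+\tfrac12q_x^2-\tfrac43q^3\Big)dx+O(t^{-2}).\tag{7.6}$$
The quadratic part is positive definite for $|x/t|<2$.

If $\operatorname{supp}b$ contains no speed $\sigma_j$, the integrand is eventually nonnegative. So the bounded function $\mathcal P_b$ converges. A general $b$ is an $L^1$ limit of such weights, so $\mathcal P_b$ converges for every $b$.

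With $x/t$ replaced by $\sigma$, the bracket in (7.6) has integral zero on $S_\sigma$. The cross terms between the solitons and $U_J$ tend to zero. Thus $-t\mathcal P_b'\ge c\,\mathcal E-o(1)$, and so
$$\inf_{[t,(1+\delta)t]}\mathcal E\to0\quad\text{as }t\to\infty,\text{ for every }\delta>0.\tag{7.7}$$

It remains to bound the oscillation of $\mathcal E$. Up to a constant and $o(1)$, $\mathcal E$ equals
$$E_b(t)=\int b(x/t)\big(\mathsf e(U)-\tfrac23q^3\big)dx.$$
Multiplication by $\zeta(x/t)$ commutes with the linear map $U\mapsto\nu_1$, up to an error $O_k(1/t)$ in $L^2$. So the calculation leading to (7.2), together with (7.3), gives
$$\Big|E_b(t)-\frac{k^3}3\int b(x/t)(\varrho_k-\varrho_{-k})\,dx\Big|\le\varepsilon_k+C_k/t,\qquad\varepsilon_k\to0\ \text{ as }k\to\infty.$$
By (7.1), the last integral has time derivative $O_k(1/t)$. So the oscillation of $\mathcal E$ on $[t,(1+\delta)t]$ is at most $2\varepsilon_k+C_k\delta+o(1)$. Choose $k$ large and then $\delta$ small. With (7.7), this proves (7.5).

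If $N$ is finite, take $J(t)=N$. Otherwise let $J(t)\to\infty$ slowly enough. Then (7.4) and (7.5) give (1.2) and (1.3), after undoing the scaling. This proves Theorem 1. ∎

### Proof of Theorem 2

The zeros of $\mathsf p_{2c}$ are $-c\pm\sqrt{3(1-c^2)}$. By Proposition 6.2 and Lemma 3.3, the listed numbers are zeros of $a$.

Conversely, let $a(k)=0$, say with $k\in D_+$, and take any $t_n\to\infty$. By Lemma 3.1, the function
$$e^{-(\operatorname{Re}k-\delta)x}\,|\Psi(k;x,t_n)|$$
vanishes at both ends. So it attains its maximum at some $x_n$.

Normalize at $x_n$ and pass to a limit profile. We obtain a nonzero column solution bounded by $e^{(\operatorname{Re}k-\delta)x}$ on $\mathbb R$. By Lemma 3.1, it is a multiple of $\Psi^\infty(k)$, and $a^\infty(k)=0$. The zero datum has $a=\lambda'\neq0$, so this profile is nonzero. It is therefore one of the solitons $S_{\sigma_j}$, and $\mathsf p_{\sigma_j}(k)=0$.

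Each soliton contributes at least one zero, and all these zeros lie in $[-2,2]$. The last two assertions of the theorem follow. ∎

### Proof of Corollary 3

By weak lower semicontinuity, some limit profile lies within distance $\delta$ of $\mathbf Q_c$. For small $\delta$ it is nonzero. So it is a translate of some $\mathbf Q_{c_j}$, with $c_j=c+O(\delta)$. Take $c_+=c_j$ and $x(t)=x_j(t)$, and use (7.3). ∎
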